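# The number of rounds needed for LOCC and for information complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every bipartite LOCC operation with local input dimension $d$ can be approximated within diamond distance $\varepsilon$ using $O(d^2\varepsilon^{-1}\log(d/\varepsilon))$ rounds. Conversely, for every $\delta>0$, some operations need $d^{2-\delta}$ rounds at a constant error. The distance to the closure of LOCC is computable. The same method answers a question of Braverman and Schneider. For a function with truth table of size $N$, $\tilde O(\sqrt N/\varepsilon)$ rounds suffice to come within $\varepsilon$ of its information complexity. The previous bound was $(N/\varepsilon)^{O(N)}$, and we show that the exponent $1/2$ is optimal. The upper bounds use the common-information coordinator of Nayyar and Teneketzis: we charge the coordinator a fee per round and smooth its value function.

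## 1. Previous work and new results

Throughout, $\log$ is base 2, $0<\varepsilon\le 1/2$, and $C,c$ denote positive absolute constants.

### 1.1 LOCC

In one *round* of LOCC (local operations and classical communication), one of $m$ parties applies a local instrument and broadcasts its outcome. At the end, the parties apply local channels and output a function of the transcript. All Hilbert spaces are finite-dimensional and all outcome sets are finite. Let $\overline{\mathrm{LOCC}}$ be the closure of the set of finite-round instruments. Distances are in diamond norm, with the outcome stored in a classical register [2].

Let $R(d,\varepsilon)$ be the least $r$ such that every bipartite instrument in $\overline{\mathrm{LOCC}}$ with local input dimensions at most $d$ is within $\varepsilon$ of an $r$-round instrument.

The following was known.

- No fixed number of rounds suffices for exact implementation, even on two qubits [2].
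- The number of outcomes per round can be bounded [2, 3].
- Perfect state discrimination can require $2d-2$ rounds [4]. Exact round separations for state transformations appear in [5].
- A tight trade-off between rounds and error holds for one three-qubit task [6].

For fixed output spaces and outcome sets, compactness gives a non-effective bound on the rounds needed for approximation. To my knowledge, no explicit upper bound on $R(d,\varepsilon)$ was known.

**Theorem 1.** Suppose all but one of the $m$ parties have input dimension at most $d$. Every instrument in $\overline{\mathrm{LOCC}}$ is within $\varepsilon$ of an instrument with at most
$$C\,m^2d^2\,\varepsilon^{-1}\log(md/\varepsilon)$$
rounds. Moreover, the distance from a given instrument to $\overline{\mathrm{LOCC}}$ can be computed to any prescribed accuracy.

The bound does not depend on the output dimensions or the number of outcomes.

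**Theorem 2.**

(a) For every $\delta>0$ there is $\varepsilon>0$ such that $R(d,\varepsilon)\ge d^{2-\delta}$ for all large $d$.

(b) $R(2,\varepsilon)\ge c\,\varepsilon^{-1/2}$ for all small $\varepsilon$.

### 1.2 Information complexity

Let $f:\mathcal A\times\mathcal B\to\{0,1\}$, let $(A,B)\sim\mu$, and put $N=|\mathcal A||\mathcal B|$. A private-coin protocol with transcript $\Pi$ has information cost $I(A;\Pi|B)+I(B;\Pi|A)$. As in [7], $\mathrm{IC}_\mu(f)$ is the infimum of this cost over finite protocols whose transcript determines $f$ correctly on every input. A round is a maximal run of bits from one player.

Let $r(N,\varepsilon)$ be the least number of rounds that achieves cost at most $\mathrm{IC}_\mu(f)+\varepsilon$ for all $\mu$ and all $f$ with table size at most $N$.

Braverman and Schneider [7] proved $r(N,\varepsilon)\le(N/\varepsilon)^{O(N)}$. They computed $\mathrm{IC}_\mu(f)$ within $\varepsilon$ in time $2^{\exp((N/\varepsilon)^{O(N)})}$. The two-bit AND function needs $\Theta(\varepsilon^{-1/2})$ rounds [8].

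The first open problem of [7] asks for the growth of $r(N,\varepsilon)$. The authors note that they have no interesting lower bound in $N$, and that it is unknown whether exponential dependence on $N$ is necessary. Their second problem asks for a faster algorithm. I know of no later improvement on either bound.

**Theorem 3.** Put $n_0=\min(|\mathcal A|,|\mathcal B|)$. Then $Cn_0\varepsilon^{-1}\log^2(N/\varepsilon)$ rounds suffice. In particular,
$$r(N,\varepsilon)\le C\sqrt N\,\varepsilon^{-1}\log^2(N/\varepsilon).$$
Moreover, $\mathrm{IC}_\mu(f)$ can be computed within $\varepsilon$ in time $(N/\varepsilon)^{O(|\mathcal A|+|\mathcal B|)}$, times a polynomial in the bit length of $\mu$.

**Theorem 4.** For every $\delta>0$ there is $\varepsilon>0$ such that $r(N,\varepsilon)\ge N^{1/2-\delta}$ for all large $N$.

Both round complexities are therefore polynomial, and the optimal exponents of $d$ and $N$ are $2$ and $1/2$. We do not determine the exponent of $1/\varepsilon$. In both problems it lies in $[1/2,1]$.

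### 1.3 Sources of the method

Nayyar and Teneketzis [1] replace a decentralized team by a fictitious coordinator. The coordinator sees only the common information and prescribes how each agent acts on its private information. It then faces a dynamic program whose state space does not grow with time. Here the common information is the transcript, and the state is a tuple of positive matrices.

The description of such dynamic programs by separately concave functions appears in [8, 9, 10]. Smoothing the value function of a restricted control problem to get an error estimate is an idea of Krylov [11].

The lower bounds use depth-robust graphs in the spirit of [12]. The example in Theorem 2(b) adapts the AND protocol of [8]. The example in Theorem 4 was suggested by the privacy of ascending auctions [13].

## 2. A compression theorem for the coordinator

### 2.1 Games

Each party has either a full matrix algebra or an algebra of diagonal matrices. Parties $2,\dots,m$ have the same algebra, of $d\times d$ matrices with $d\ge2$. Put $\nu=d$ if this algebra is full and $\nu=1$ if it is diagonal.

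A *state* is a tuple $P=(P_1,\dots,P_m)$ of positive semidefinite elements of these algebras. A *tree* is a finite rooted tree labelled by states, in which each internal node has an owner $i$. The children of the node agree with it outside coordinate $i$, and their $i$-th coordinates sum to its $i$-th coordinate.

A *game* consists of a density matrix $\rho$ and a continuous function $g$ on states. We require $g$ to be nondecreasing and positively homogeneous of degree one in each coordinate. We also require, for a fixed $L\ge1$,
$$0\le g\le Lw,\qquad w(P):=\operatorname{tr}\rho(P_1\otimes\dots\otimes P_m).$$
The *payoff* of a tree is the sum of $g$ over its leaves. The *value* $V(g)$ is the supremum of the payoffs of trees with root $I=(I,\dots,I)$.

For a state $S$ with $w(S)>0$, the *conditioned game* is
$$g_S(P)=g(S^{1/2}PS^{1/2})/w(S),$$
with products taken coordinatewise and $w$ transformed in the same way.

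Every tree with root $S$ is the image, under $P\mapsto S^{1/2}PS^{1/2}$, of a tree of the same shape with root $I$. To see this, conjugate the labels by the pseudo-inverse of $S^{1/2}$. Then add the projections onto the kernels of the $S_i$ at the root, and split them evenly at each move. Hence the supremum of payoffs from $S$ is $w(S)V(g_S)$.

For $0<\eta\le1$, put $\sigma^2=\eta/\nu$. Let $Z$ be a random element of the algebra whose free entries are independent standard complex Gaussians. Define
$$G=I+\sigma Z,\qquad P^G=G^\dagger PG/(1+\eta).$$
Then $\mathbb E\,I^G=I$. For a state $P$, the notation $P^G$ means that this map is applied independently to coordinates $2,\dots,m$. For any function $F$, write $\tilde F(P)=\mathbb E F(P^G)$.

Call a game *stable* if $\tilde g\ge g-3m\eta w$ for every $\eta\in(0,1]$.

**Theorem 5.** Consider a class of stable games, with common algebras and common $L$, that is closed under conditioning. Each game in the class has a tree with root $I$, payoff at least $V(g)-\varepsilon$, and depth at most
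$$C\,m^2d\nu\,\log(mdL/\varepsilon)\,(\varepsilon^{-1}+\log L).$$

### 2.2 Smoothing an almost concave function

In this subsection $\|\cdot\|$ is the Frobenius norm, and $u$ is a linear functional that is nonnegative on the positive cone.

**Lemma 6.** Let $J$ be a Borel function on positive definite matrices with $0\le J\le\lambda u$. For $P>0$ and Hermitian $H$ in the algebra,
$$\Big|\frac{d^2}{dt^2}\tilde J(P+tH)\Big|_{t=0}\le C\lambda\sigma^{-2}\,\tilde u(P)\,\|P^{-1/2}HP^{-1/2}\|^2 .$$

*Proof.* Work in an eigenbasis of $P$, with eigenvalues $p_1\ge\dots\ge p_d$. Put $S=P^{-1/2}HP^{-1/2}$ and $s=\|S\|$. Take the Cholesky factorization $I+tS=U_t^\dagger U_t$, with $U_t$ upper triangular. With primes denoting derivatives at $0$,
$$U'+U'^\dagger=S,\qquad U''+U''^\dagger=-2U'^\dagger U'.$$
A triangular matrix $X$ with real diagonal satisfies $\|X\|\le\|X+X^\dagger\|$. Thus $\|U'\|\le s$ and $\|U''\|\le2s^2$.

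Set $K_t=P^{-1/2}U_t^{-1}P^{1/2}$. This matrix lies in the algebra, $K_0=I$, and $K_t^\dagger(P+tH)K_t=P$. The conjugation multiplies entry $(j,k)$, for $j\le k$, by $\sqrt{p_k/p_j}\le1$. Therefore
$$\|K'\|\le s,\qquad\|K''\|\le4s^2 .$$

Left multiplication by $K_t$ has real Jacobian $|\det K_t|^{2\nu}$. Substituting $K_tG$ for $G$ gives $\tilde J(P+tH)=\mathbb E[J(P^G)e^{\ell_t}]$, where
$$\ell_t=2\nu\ln|\det K_t|-\sigma^{-2}\big(\|K_tG-I\|^2-\|G-I\|^2\big).$$
Gaussian decay justifies differentiating under the expectation. Define
$$\xi(X)=-2\sigma^{-1}\operatorname{Re}\langle Z,X\rangle-2\operatorname{Re}\big(\langle Z,XZ\rangle-\nu\operatorname{tr}X\big).$$
Direct differentiation gives
$$\ell'=\xi(K'),\qquad \ell''=\xi(K'')-2\nu\operatorname{Re}\operatorname{tr}(K'^2)-2\sigma^{-2}\|K'G\|^2.$$

The variable $\langle Z,XZ\rangle$ has mean $\nu\operatorname{tr}X$ and variance $\nu\|X\|^2$. Since $1\le\nu\le\sigma^{-2}$, we get $\mathbb E\,\xi(X)^2\le16\sigma^{-2}\|X\|^2$. Also $\mathbb E\|K'G\|^2=(1+\eta)\|K'\|^2$. Hence
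$$\mathbb E|\ell''+\ell'^2|\le C\sigma^{-2}s^2 .$$

The second derivative in the statement is bounded in absolute value by $\lambda\,\mathbb E[u(P^G)\,|\ell''+\ell'^2|]$. Both $u(P^G)$ and $\ell''+\ell'^2$ are Gaussian polynomials of degree at most four. The $L^2$ norm of such a polynomial is at most an absolute constant times its $L^1$ norm [14, Ch. 5]. Cauchy–Schwarz finishes the proof. ∎

**Lemma 7.** Let $F\ge0$ be Borel and positively homogeneous of degree one on the positive cone. Suppose that, for every finite family $(P^k)$,
$$\sum_kF(P^k)\le F\Big(\sum_kP^k\Big)+\lambda u\Big(\sum_kP^k\Big).$$
Then:

(i) $\tilde F(I)\le F(I)+\lambda u(I)$.

(ii) If $Q=\sum_k\pi_kQ^k$ is a convex combination of positive definite elements with $\tilde u(Q^k)=1$, then
$$\sum_k\pi_k\tilde F(Q^k)-\tilde F(Q)\le C\lambda\sigma^{-2}\Big(\ln\det Q-\sum_k\pi_k\ln\det Q^k\Big).$$

*Proof.* Let $F^*(P)$ be the supremum of $\sum_kF(P^k)$ over all decompositions $P=\sum_kP^k$. This function is homogeneous and superadditive, hence concave. The difference $J=F^*-F$ satisfies $0\le J\le\lambda u$. Jensen's inequality gives $\tilde F(I)\le F^*(I)$, which proves (i).

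For (ii), $\mathbb EF^*(P^G)$ is concave in $P$, because $P\mapsto P^G$ is linear. The second derivative of $-\ln\det$ at $P$ in direction $H$ is $\|P^{-1/2}HP^{-1/2}\|^2$. By Lemma 6, $-\tilde J+C\lambda\sigma^{-2}\ln\det$ is concave on $\{P>0:\tilde u(P)=1\}$. Adding these two concave functions shows that $\tilde F+C\lambda\sigma^{-2}\ln\det$ is concave there. ∎

### 2.3 Charging for rounds

Call a node *charged* if its owner is not party 1. The *cost* of a tree is the sum of $w$ over its charged nodes. In a tree with root $I$, the weights $w$ define a random root-to-leaf path, and the cost is the expected number of charged nodes on that path.

**Proposition 8.** For a stable game and $0<\delta\le1/4$, there is a tree with root $I$, payoff at least $V(g)-\delta$, and cost at most
$$B(\delta)=Cm^2d\nu\,\delta^{-1}\log(mdL/\delta).$$

*Proof.* Fix a fee $\lambda>0$. Let $W(P)$ be the supremum of $\text{payoff}-\lambda\cdot\text{cost}$ over trees with root $P$. Then $g\le W\le Lw$, and $W$ is homogeneous in each coordinate. By the correspondence with trees rooted at $I$, it is a supremum of continuous functions, hence Borel.

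Joining trees at a common root shows that, whenever party $i$ splits $P$ into states $P^k$,
$$\sum_kW(P^k)\le W(P)+\lambda w(P)\,\mathbf 1_{i\ne1}.\tag{1}$$

Take any tree with root $I$, of any depth, and let $v$ be its payoff. Fix $0<\kappa\le1/2$. In every label and every coordinate $i\ge2$, apply the linear map
$$P_i\mapsto(1-\kappa)P_i+\kappa\,(\operatorname{tr}P_i)\,I/d.\tag{2}$$
The result is again a tree with root $I$. By monotonicity, its payoff is at least $v-m\kappa L$. By stability, its leaves satisfy
$$\sum_{\text{leaves}}\tilde W\ \ge\ \sum_{\text{leaves}}\tilde g\ \ge\ v-m\kappa L-3m\eta.\tag{3}$$

The function $\tilde w$ is nonnegative and multilinear, and $\tilde w(I)=1$. So there is a random path that visits each node $P$ with probability $\tilde w(P)$. Nodes of probability zero have $\tilde W=0$.

Normalize the labels along this path. Whenever party $i$ makes a move of conditional probability $\pi$, divide coordinate $i$ by $\pi$ from then on. The normalized states $Q$ satisfy $\tilde w(Q)=1$. The left side of (3) equals $\mathbb E\tilde W(Q^{\rm end})$.

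By (1), a move of party 1 does not increase $\tilde W(Q)$ in expectation.

At a move of party $i\ge2$, every nonzero child coordinate is positive definite, so that child has positive probability. Hence $Q_i$ is the average of its next values. Apply Lemma 7(ii) to $W$ as a function of coordinate $i$, with the other coordinates fixed and averaged over their noise. Its hypothesis follows from (1). Summing along the path, the bounds telescope:
$$\mathbb E\tilde W(Q^{\rm end})\le\tilde W(I)-C\lambda\sigma^{-2}\,\mathbb E\sum_{i\ge2}\ln\det Q_i^{\rm end}.\tag{4}$$

We now bound the last sum. By (2),
$$\ln\det Q_i\ge d\ln(\kappa/d)+d\ln\operatorname{tr}Q_i.$$
Since $Q_i\le(\operatorname{tr}Q_i)I$, we also have
$$1=\tilde w(Q)\le\tilde w(Q_1,I,\dots,I)\prod_{i\ge2}\operatorname{tr}Q_i .$$
The first factor on the right is a nonnegative supermartingale that starts at 1, so its expected logarithm is at most 0. It follows that $\mathbb E\sum_{i\ge2}\ln\operatorname{tr}Q_i^{\rm end}\ge0$.

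Lemma 7(i), applied one coordinate at a time, gives $\tilde W(I)\le W(I)+m\lambda$. Combine these bounds with (3) and (4), and take the supremum over trees:
$$V(g)-W(I)\le m\kappa L+3m\eta+C\lambda\,m\,d\nu\,\eta^{-1}\ln(d/\kappa).$$

Choose $\kappa=\delta/(6mL)$ and $\eta=\delta/(18m)$, and choose $\lambda$ to make the last term $\delta/6$. Then some tree satisfies
$$\text{payoff}-\lambda\cdot\text{cost}\ge V(g)-\delta.$$
Its payoff is at most $V(g)$, so its cost is at most $\delta/\lambda\le B(\delta)$. ∎

### 2.4 Proof of Theorem 5

Let $e(r)$ be the supremum, over the class, of the value lost by allowing at most $r$ charged nodes on each path. Then $e(0)\le L$.

Take the tree of Proposition 8 and cut each path just after its $\lceil4B(\delta)\rceil$-th charged node. By Markov's inequality, the cut states have total weight at most $1/4$.

The subtree removed at a cut state $S$ had payoff at most $w(S)V(g_S)$, or zero if $w(S)=0$. Replace it by a nearly optimal tree with at most $r$ charged nodes per path. Since $g_S$ is in the class,
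$$e\big(r+\lceil4B(\delta)\rceil\big)\le\delta+e(r)/4 .$$

Applying this $O(1+\log L)$ times with $\delta=1/4$ brings the loss to at most 1. Once $e(r)\le2^{-j}$, the choice $\delta=2^{-j-2}$ brings it to at most $2^{-j-1}$. Stop when it is at most $\varepsilon/2$.

The numbers of charged nodes added in this second phase grow geometrically, so they sum to $O(B(\varepsilon/8))$. Finally, merge consecutive moves of party 1. A path with $r$ charged nodes then has length at most $2r+1$. ∎

### 2.5 Computing the value

Let $r$ be the depth bound in Theorem 5, and let $D$ be the largest matrix size. Put $\kappa=\varepsilon/(mL)$ and $\gamma=\varepsilon/(rL)$. The *grid* of a party consists of the positive definite elements of its algebra whose entries are Gaussian integers of modulus at most $4D^2/(\gamma\kappa)$.

Every nonzero $P$ with $P\ge\kappa(\operatorname{tr}P)I/D$ can be rounded up to a multiple $P'$ of a grid element, with $P\le P'\le(1+\gamma)P$. Indeed, scale $P$ to have least eigenvalue $2D/\gamma$, round its entries, and add $DI$.

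On tuples of grid elements define $U_0=g$ and
$$U_{t+1}(Q)=\max_i\ \max\Big\{\sum_\Gamma c_\Gamma\, U_t(\Gamma,Q_{-i}):\ c_\Gamma\ge0,\ \sum_\Gamma c_\Gamma\Gamma\le Q_i\Big\},\tag{5}$$
where $\Gamma$ ranges over the grid of party $i$. Extend $U_t$ homogeneously. We claim that
$$V(g)-3\varepsilon\le U_r(I)\le V(g).\tag{6}$$

For the upper bound, the unused remainder in (5) can be made a leaf, and its payoff is nonnegative.

For the lower bound, take the tree of Theorem 5. Apply (2) in all coordinates, each with its own dimension, and delete nodes with a zero coordinate. This loses at most $\varepsilon$.

Suppose a subtree of depth at most $t$ has root $P\le Q$, where $Q$ is a tuple of multiples of grid elements. Then $U_t(Q)$ is at least $(1+\gamma)^{-t}$ times the payoff of the subtree. For a leaf, this is monotonicity of $g$. For the induction step, round the children up and divide them by $1+\gamma$, which gives a feasible point of (5). This proves (6).

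An error of at most $\zeta\prod_i\operatorname{tr}Q_i$ in $U_t$ causes at most the same error in $U_{t+1}$. So rounding errors only add. Each step of (5) with rational data is a compact semialgebraic optimization. Therefore $V(g)$ is computable whenever $g$ is. For diagonal algebras, each step is a linear program.

## 3. The upper bounds

### Proof of Theorem 1

By embedding smaller input spaces, assume that parties $2,\dots,m$ have dimension exactly $d\ge2$.

The *effect* of a completely positive (CP) map $\mathcal E$ is $\mathcal E^*(I)$. We use the following standard factorization. If the effect is $K^\dagger K$, then
$$\mathcal E=\Phi(K\cdot K^\dagger)\quad\text{for some channel }\Phi.\tag{7}$$
To construct $\Phi$, multiply the Kraus operators of $\mathcal E$ on the right by the pseudo-inverse of $K$, and complete the map arbitrarily on the orthogonal complement of the range of $K$.

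A *test* consists of a state $\psi$ on the inputs and a reference system, together with operators $0\le M_j\le I$. Its value on an instrument $\Lambda=(\Lambda_j)$ is
$$t(\Lambda)=\sum_j\operatorname{tr}M_j(\Lambda_j\otimes\mathrm{id})(\psi).$$
Let $\rho$ be the input marginal of $\psi$, and define
$$g_t(P)=\max\ \operatorname{tr}M_j(\mathcal E_1\otimes\dots\otimes\mathcal E_m\otimes\mathrm{id})(\psi).$$
The maximum is over $j$ and over local CP maps with effects $P_1,\dots,P_m$ into the prescribed output spaces.

We check the hypotheses of Theorem 5.

- The function $g_t$ is homogeneous and monotone, and $0\le g_t\le w$.
- By (7) with $K=P_i^{1/2}$, it is a maximum over a fixed compact set of channels. So it is continuous, and computable from the test.
- By (7) with $K=P_i^{1/2}S_i^{1/2}$, conditioning on $S$ only replaces $\psi$ by its normalized post-measurement state.
- The map $\mathcal E_i(G\cdot G^\dagger)/(1+\eta)$ has effect $P_i^G$. Its expectation is $\mathcal E_i/(1+\eta)$ plus a CP map. Hence $\tilde g_t\ge(1+\eta)^{-m}g_t$, and the game is stable.

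Labelling each partial transcript of a protocol by its accumulated local effects gives a tree. Conversely, by (7), every tree can be implemented in as many rounds as its depth, with any prescribed CP maps of the correct effects at its leaves. Thus $V(g_t)$ is the maximum of $t$ on $\overline{\mathrm{LOCC}}$.

Theorem 5, with $L=1$ and $\nu=d$, gives a number $r$ of the stated order such that every test has an $r$-round protocol of value at least $V(g_t)-\varepsilon/4$.

Viewed as linear functionals, tests form a convex set, because tests can be mixed using a flag in the reference system. This set is compact, because a reference as large as the input suffices. For instruments,
$$\|\Lambda-\Lambda'\|_\diamond=2\max_t t(\Lambda-\Lambda').$$
So for every convex set $\mathcal K$ of instruments, the minimax theorem gives
$$\operatorname{dist}(\Lambda,\mathcal K)=2\max_t\Big(t(\Lambda)-\sup_{\mathcal K}t\Big).\tag{8}$$

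Take $\mathcal K$ to be the convex hull of the $r$-round instruments. Its elements need at most $r+1$ rounds. By (8), it is within $\varepsilon/2$ of every $\Lambda\in\overline{\mathrm{LOCC}}$.

For computability, apply (8) with $\mathcal K=\overline{\mathrm{LOCC}}$. Search a finite net of tests and compute each $V(g_t)$ by (6). ∎

### Proof of Theorem 3

Assume $|\mathcal B|=n_0\ge2$, since the case $n_0=1$ is trivial. Use diagonal algebras and $\rho=\mu$.

Put $\phi(x)=x\log x$. For a nonnegative array $p$ of total mass $|p|$, define
$$\mathcal H(p)=\sum_a\phi\Big(\sum_bp(a,b)\Big)+\sum_b\phi\Big(\sum_ap(a,b)\Big)-2\sum_{a,b}\phi(p(a,b)).$$
This equals $|p|$ times $H(A|B)+H(B|A)$ under the law $p/|p|$. It is nonnegative, homogeneous and concave, hence monotone. It is at most $|p|\log N$.

For a state $P$, put $p(a,b)=\mu(a,b)P_1(a)P_2(b)$ and
$$g(P)=\max\{\mathcal H(p\,\mathbf 1_{S\times T}):\ f\text{ is constant on }S\times T\}.$$
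These are games with $L=\log N$. Conditioning only changes $\mu$.

We check stability. The noise multiplies column $b$ by a variable $\zeta_b$ of mean 1 and variance $(2\eta+\eta^2)/(1+\eta)^2\le2\eta$. Therefore $\mathbb E\phi(\zeta_b)\le2\eta/\ln2\le3\eta$. Apply Jensen's inequality to the first sum in $\mathcal H$. In the other two sums use
$$\mathbb E\phi(\zeta_bx)=\phi(x)+x\,\mathbb E\phi(\zeta_b).$$
The expected decrease of $\mathcal H$ is at most $3\eta|p|$. Applying this on the maximizing rectangle proves stability.

Protocols correspond to trees: $P_1(a)P_2(b)$ is the probability of reaching a node on input $(a,b)$. The information cost is
$$\mathcal H(\mu)-\sum_{\rm leaves}\mathcal H(p).$$
The leaves of a correct protocol are monochromatic rectangles. So its cost is $\mathcal H(\mu)$ minus its payoff.

Conversely, any tree can be completed to a correct protocol in three more rounds. At each leaf the players check whether their inputs lie in the maximizing rectangle, and they exchange their inputs if not. The resulting cost is at most $\mathcal H(\mu)$ minus the payoff.

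Hence $\mathrm{IC}_\mu(f)=\mathcal H(\mu)-V(g)$. Theorem 5, with $d=n_0$ and $\nu=1$, gives the round bound. In (5), both the number and the size of the linear programs are $(N/\varepsilon)^{O(|\mathcal A|+|\mathcal B|)}$. ∎

## 4. A graph that has no short schedule

Consider a directed graph with a labelling $T$ of its vertices by $\{1,\dots,r,\infty\}$. Call an edge $(s,s')$ *violated* if $T(s')$ is finite and $T(s')\le T(s)$.

**Lemma 9.** For each $\ell\ge2$ there is an acyclic multigraph with $n=2^\ell$ vertices and $M=n\ell^3$ edges that has the following property. For $r\le n$ and any random labelling, let $\varphi$ be the expected fraction of finite labels and $\beta$ the expected fraction of violated edges. Then
$$\varphi\Big(1-\frac{\log r}{\ell}\Big)\le2\Big(\beta+\frac1\ell\Big)^{1/4}+\frac1\ell .$$

*Proof.* By concavity it suffices to treat deterministic labellings.

The vertices are the strings in $\{0,1\}^\ell$. Sample an edge as follows. Choose a length uniformly in $\{0,\dots,\ell-1\}$ and a uniform prefix $z$ of that length. Let $s$ and $s'$ be independent uniform extensions of $z0$ and $z1$. Such edges increase in lexicographic order.

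Fix $T$, and let $\beta_0$ be the probability that a sampled edge is violated. For finite $j$, let $p_z(j)$ and $q_z(j)$ be the frequencies of label $j$ among the extensions of $z0$ and $z1$. Put $\omega_z=\sum_j\min(p_z(j),q_z(j))$. Given $z$, the violation probability is at least $\omega_z^2/2$. So $\mathbb E\omega_z^2\le2\beta_0$.

Let $X$ be a uniform vertex, and put $\varphi_j=\Pr[T(X)=j]$. By convexity,
$$\sum_{j\le r}\varphi_jH(X\mid T(X)=j)=\sum_{j\le r}\varphi_j\log(\varphi_jn)\ge\varphi(\ell-\log r)-1.$$
Now expand the left side bit by bit, and use the binary entropy bound $h(x)\le2\sqrt{x(1-x)}$. This bounds it above by
$$\ell\,\mathbb E_z\sum_j\sqrt{p_z(j)q_z(j)}\le\ell\,\mathbb E_z\sqrt{2\omega_z}\le2\ell\beta_0^{1/4}.$$

Finally, sample $M$ edges independently. For a fixed labelling, Hoeffding's inequality gives $\Pr[\beta_0>\beta+1/\ell]\le e^{-2n\ell}$. There are at most $(n+1)^n<e^{2n\ell}$ labellings, so some sample works for all of them. ∎

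Call the vertices and edges of this graph *objects*. Alice owns the vertices and Bob owns the edges. Fix a linear order on the objects such that $s<e<s'$ for each edge $e=(s,s')$.

## 5. Proof of Theorem 2

### 5.1 Probing a protocol

Write $\tau=\operatorname{tr}/d$. Give each party one half of a maximally entangled state whose other half is that party's own reference system. The protocol does not act on the references.

A partial transcript with effects $(P,Q)$ has probability $\tau(P)\tau(Q)$. The normalized effects $A_t=P/\tau(P)$ and $B_t=Q/\tau(Q)$ after round $t$ are martingales, and each changes only in its owner's rounds. The state of Alice's reference is $A_t^{\mathsf T}/d$, and similarly for Bob. By merging and padding rounds, we may assume that the speakers alternate for exactly $r$ rounds.

Our target instruments are finite trees that output their leaf $z$. If this leaf has probability $\pi_z$ and normalized effects $A(z),B(z)$, its Kraus operator is $\sqrt{\pi_z}\,A(z)^{1/2}\otimes B(z)^{1/2}$. On the probe, the output given $z$ is a pure state $\psi_z$.

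Suppose an $r$-round protocol is within $\varepsilon$ of the target. Let $Z$ be its outcome, and let $\omega$ be its output state given the full transcript. The law of $Z$ is within total variation distance $\varepsilon/2$ of $\pi$.

Testing with the projection $\sum_z|z\rangle\langle z|\otimes\psi_z$ gives $\mathbb E(1-\operatorname{tr}\omega\psi_Z)\le\varepsilon/2$. Hence $\mathbb E\|\omega-\psi_Z\|_1^2\le2\varepsilon$. Taking partial traces,
$$\mathbb E\big(\tau|A_r-A(Z)|\big)^2\le2\varepsilon,\qquad\mathbb E\big(\tau|B_r-B(Z)|\big)^2\le2\varepsilon.\tag{9}$$

Let $\mathbb E_t$ denote conditional expectation given the first $t$ rounds. For a scalar or matrix function $X$ of the transcript, define
$$\mathsf D_BX=\sum_{t\text{ a round of Bob}}(\mathbb E_tX-\mathbb E_{t-1}X),$$
and define $\mathsf D_A$ in the same way. These are orthogonal projections in $L^2$. They are also martingale transforms, so they satisfy the following published inequalities, with constants independent of $d$ and $r$:
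$$\mathbb E\,\tau\,\mathbf 1_{(x,\infty)}(|\mathsf D_BX|)\le\frac Cx\,\mathbb E\tau|X|,\qquad\mathbb E\tau|\mathsf D_BX|^4\le C\,\mathbb E\tau|X|^4.\tag{10}$$
The first is Randrianantoanina's weak type $(1,1)$ inequality [15]. The second is due to Pisier and Xu [16].

### 5.2 Forcing an order

For a $\pm1$-valued function $x$ of the transcript, let $T(x)$ be the first time $t$ with $|\mathbb E_tx|\ge1/2$.

**Lemma 10.** Let $x,y$ be $\pm1$-valued functions of the transcript, with $|\mathbb Ey|<1/2$. Put
$$q=\mathbb E\big[(\mathsf D_Bx)^2+(\mathsf D_Ay)^2+(\mathsf D_A(xy))^2\big].$$
Then $\Pr[T(y)\le T(x)]\le400\sqrt q$. The same holds with Alice and Bob exchanged.

*Proof.* Put $a_t=\mathbb E_tx$, $b_t=\mathbb E_ty$ and $c_t=\mathbb E_t(xy)$. Writing $\Delta$ for increments, let
$$S=\sum_t|\Delta a_t|\big(|\Delta b_t|+|\Delta c_t|\big).$$
Each of the three martingales has expected quadratic variation at most 1. Applying Cauchy–Schwarz separately to Alice's and Bob's rounds gives $\mathbb ES\le4\sqrt q$.

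The conditional covariances satisfy
$$c_t-a_tb_t=\mathbb E_t\sum_{k>t}\Delta a_k\Delta b_k,\qquad b_t-a_tc_t=\mathbb E_t\sum_{k>t}\Delta a_k\Delta c_k .$$
Therefore
$$|b_t|(1-a_t^2)=|(b_t-a_tc_t)+a_t(c_t-a_tb_t)|\le\mathbb E_tS.$$

By Doob's inequality, except with probability $400\sqrt q$ we have $\mathbb E_tS\le1/100$ for all $t$. In particular, $S\le1/100$ on this event.

Suppose that on this event $t=T(y)\le T(x)$. Then $t\ge1$ and $|a_{t-1}|<1/2$, so $|b_{t-1}|\le1/75$. Also $|b_t|\ge1/2$, so $a_t^2\ge0.98$. Both $|\Delta a_t|$ and $|\Delta b_t|$ then exceed $0.4$. This contradicts $S\le1/100$. ∎

### 5.3 Proof of part (a)

Take the graph of Lemma 9, with $\ell$ maximal subject to $3M\le\binom d2$. Then $M\ge cd^2$ and $n=d^{2-o(1)}$.

**The target.** The outcome $z$ assigns a sign to each object. For each edge $e=(s,s')$:

- give Alice the three monomials $z_s,\ z_{s'},\ z_ez_{s'}$;
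- give Bob the two monomials $z_e,\ z_sz_e$.

The last variable of each monomial, in the order of objects, belongs to the owner of the monomial.

Give each monomial its own position above the diagonal of its owner's $d\times d$ matrix, and a fixed sign $\theta$. Let $X_A(z)$ and $X_B(z)$ be the symmetric matrices with these signed monomials as entries, and zeros elsewhere. Let $X_A^k$ and $X_B^k$ retain only the monomials in the first $k$ objects.

At step $k$, only the matrix of the owner of object $k$ changes. It changes by $z_k$ times a matrix determined by earlier signs.

The target protocol generates the signs in order and maintains the normalized effects
$$I+X_A^k/(16\sqrt d),\qquad I+X_B^k/(16\sqrt d).$$
At each step the owner's current normalized effect is the average of its two possible successors. So the step is a valid measurement as long as both successors are positive.

If either candidate for the next matrix $X^k$ has operator norm above $8\sqrt d$, the parties stop measuring. They produce this sign and all later signs by fair coins. Call such a $z$ *bad*. In all cases $\pi_z$ is uniform, and $A(z)$ and $B(z)$ have spectrum in $[1/2,3/2]$.

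To choose the signs $\theta$, fix $z$ and take them at random. For a candidate matrix $X$ and a real unit vector $v$, Hoeffding's inequality gives
$$\Pr[|v^{\mathsf T}Xv|>4\sqrt d]\le2e^{-4d}.$$
A $1/4$-net of size $9^d$ then gives $\Pr[\|X\|_{\rm op}>8\sqrt d]\le2e^{-d}$. There are at most $2d^2$ candidates for each $z$. So we can fix the signs $\theta$ such that only an $o(1)$ fraction of the $z$ are bad.

**The lower bound.** Consider an $r$-round approximation with $r\le n$ and $\varepsilon<1/2$. Since $\mathsf D_BA_r=0$,
$$Y:=\mathsf D_BA(Z)=\mathsf D_B\big(A(Z)-A_r\big).$$
By (9) and (10), the distribution function of $|Y|$ is at most $C\sqrt\varepsilon/x$. Since $A(Z)$ is bounded, (10) also gives $\mathbb E\tau Y^4\le C$. Splitting the spectrum at $x=\varepsilon^{-1/6}$ yields
$$\mathbb E\tau Y^2\le C\sqrt\varepsilon\,x+C/x^2\le C\varepsilon^{1/3}.$$

The matrix $A(Z)-I-X_A(Z)/(16\sqrt d)$ vanishes unless $Z$ is bad, and the normalized trace of its square is at most 1. The outcome $Z$ is bad with probability at most $\varepsilon+o(1)$. Since $\mathsf D_B$ is a contraction in $L^2$,
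$$\frac2{d^2}\sum_{\text{Alice's monomials }x}\mathbb E\big(\mathsf D_Bx(Z)\big)^2=\frac1d\,\mathbb E\tau\big[(\mathsf D_BX_A(Z))^2\big]\le C\varepsilon^{1/3}+o(1).$$
The same bound holds for Bob's monomials and $\mathsf D_A$.

Each sign $Z_k$ has $|\mathbb EZ_k|\le\varepsilon<1/2$. Label each vertex $s$ by $T(Z_s)\in\{1,\dots,r\}$. If $e=(s,s')$ is violated, then $T(Z_e)\le T(Z_s)$ or $T(Z_{s'})\le T(Z_e)$.

Apply Lemma 10 to $(Z_s,Z_e)$ and, with the players exchanged, to $(Z_e,Z_{s'})$. Averaging over the $M\ge cd^2$ edges gives $\beta\le C\varepsilon^{1/6}+o(1)$. Lemma 9, with $\varphi=1$, now gives
$$r\ge n^{1-C\varepsilon^{1/24}-o(1)}.$$
Since $n=d^{2-o(1)}$, part (a) follows. ∎

### 5.4 Proof of part (b)

Let $d=2$, $p_t=\langle1|A_t|1\rangle/2$ and $q_t=\langle1|B_t|1\rangle/2$. Define the $C^2$ function
$$F(p,q)=q^3-3pq^2+(p-q)_+^3=p^3-3p^2q+(q-p)_+^3 .$$

The target uses diagonal effects and starts at $p=q=1/2$. Put $k=\lceil\varepsilon^{-1/2}\rceil$. The party with the smaller value, Alice on a tie, splits that value into $0$ and $\min(1,\max(p,q)+1/k)$. The protocol stops when a value is 0 or both values are 1.

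There are at most $k$ moves, and each raises $\mathbb EF$ by at most $k^{-3}$. So at the end $\mathbb EF\le F(\frac12,\frac12)+\varepsilon$. Since $pq$ is a martingale, $(1,1)$ is reached with probability $1/4$. So at the end $\mathbb E\max(p,q)\ge5/8$.

Now take an $r$-round approximation, and expand $F(p_r,q_r)$ to first order at the target point $(p(Z),q(Z))$. By (9), the expected remainder is $O(\varepsilon)$. The expected Taylor polynomial is the expectation of a bounded observable on the outcome and the references. So it is within $O(\varepsilon)$ of its value for the target. Hence
$$\mathbb EF(p_r,q_r)\le F(\tfrac12,\tfrac12)+C\varepsilon.$$
By (9) again, $\mathbb E\max(p_r,q_r)\ge\tfrac58-C\sqrt\varepsilon$.

Let $\theta_t\ge0$ be the conditional expected increase of $\max(p,q)$ in round $t$. In a round of Alice, put $u=p-q$. Jensen's inequality gives
$$\mathbb E_{t-1}(u_t)_+^3\ge\big((u_{t-1})_++\theta_t\big)^3\ge(u_{t-1})_+^3+\theta_t^3 .$$
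So $F$ rises by at least $\theta_t^3$ in conditional expectation. Bob's rounds are symmetric. Therefore
$$C\varepsilon\ge\sum_t\mathbb E\theta_t^3\ge r^{-2}\Big(\sum_t\mathbb E\theta_t\Big)^3\ge r^{-2}\big(\tfrac18-C\sqrt\varepsilon\big)^3.$$
This proves part (b). ∎

## 6. Proof of Theorem 4

**The function.** Use the graph of Lemma 9. Alice has a *level* $x$, which is a vertex or $\infty$. Bob has a level $y$, which is an edge or $\infty$. The symbol $\infty$ lies above all objects.

To sample the levels $(X,Y)$, choose a uniform edge $e=(s,s')$ and then choose uniformly among
$$(s,e),\qquad(s,\infty),\qquad(s',e),\qquad(\infty,e).$$
Put $K=\min(X,Y)$.

For each level of each player, define a set $O$ that contains all values of $K$ possible at that level:

- for a vertex, the vertex and its incoming edges;
- for an edge $e=(s,s')$, the set $\{s,e\}$;
- for Alice's $\infty$, all edges;
- for Bob's $\infty$, all vertices.

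For Alice's level $x$, put $k_x=\lceil\log|O_x|\rceil$. Fix a map $\iota_x$ from objects to $\mathbb F_2^{k_x}$ that is injective on $O_x$. Alice's input is $(x,u)$, where $u:\mathbb F_2^{k_x}\to\mathbb F_2$ is affine. Bob's input $(y,v)$ is defined in the same way. Under $\mu$, the affine functions $U,V$ are independent and uniform given the levels.

Set
$$f\big((x,u),(y,v)\big)=u\big(\iota_x(\min(x,y))\big)\oplus v\big(\iota_y(\min(x,y))\big),$$
except that $f=0$ when $x=y=\infty$.

Each player has at most $4(n+2M)\le12M$ inputs. Choose $\ell$ maximal with $(12M)^2\le N$. Then $n=N^{1/2-o(1)}$.

**Step 1: a nearly optimal protocol is nearly private.** The information cost of a protocol equals $H(A|B)+H(B|A)$ minus the residual entropy $H(A|B,\Pi)+H(B|A,\Pi)$. The residual entropy is at most
$$H(Y|X,\Pi)+H(U|X,\Pi)+H(X|Y,\Pi)+H(V|Y,\Pi).$$

Fix a level $x$ and a leaf of a correct protocol. Suppose that $K$ can take $j$ values given this level and leaf. The leaf is a monochromatic rectangle, so the values of $U$ at $j$ distinct points are determined. The affine span of these points has dimension at least $\log j$. So at most $2^{k_x}/j$ functions $U$ remain possible. Hence
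$$H(K|X,\Pi)+H(U|X,\Pi)\le\mathbb Ek_X.$$
The same holds for Bob. Thus the residual entropy is at most
$$H(Y|X,K,\Pi)+H(X|Y,K,\Pi)+\mathbb Ek_X+\mathbb Ek_Y .$$

Compare this with the ascending protocol. It goes through the objects in order, and each owner says whether that object is their level. At the first "yes", both players announce their bit in the formula for $f$. If there is no "yes", the output is 0. This protocol is correct, and its residual entropy is exactly
$$H(Y|X,K)+H(X|Y,K)+\mathbb Ek_X+\mathbb Ek_Y.$$
So every correct protocol of cost at most $\mathrm{IC}_\mu(f)+\varepsilon$ satisfies
$$I(Y;\Pi|X,K)+I(X;\Pi|Y,K)\le\varepsilon.\tag{11}$$

Let $\Pi_{x,y}$ be the law of the transcript at levels $x,y$, with uniform affine functions. Write $\mathsf h^2(P,Q)=\sum(\sqrt P-\sqrt Q)^2$. Relative entropy dominates $\mathsf h^2$, so for any distribution $P_0$,
$$\tfrac12D(P\|P_0)+\tfrac12D(Q\|P_0)\ge\tfrac14\mathsf h^2(P,Q).$$
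Apply this in (11), with $P_0$ the law of $\Pi$ given $K$. Each player holds the minimum with probability $1/2$, so
$$\mathbb E_e\big[\mathsf h^2(\Pi_{s,e},\Pi_{s,\infty})+\mathsf h^2(\Pi_{s',e},\Pi_{\infty,e})\big]\le8\varepsilon.\tag{12}$$

**Step 2: privacy gives a schedule.** Suppose the protocol has $r\le n$ rounds. The probability of a partial transcript $\pi$ at levels $x,y$ factors as $a_x(\pi)b_y(\pi)$. Each factor starts at 1 and changes only in its owner's rounds.

Run the protocol at levels $(\infty,\infty)$. For a vertex $s$, let $T(s)$ be the first round after which $a_s\le\frac34a_\infty$. For an edge $e$, let $T(e)$ be the first round after which $b_e\le\frac34b_\infty$. Use the label $\infty$ if there is no such round. A vertex and an edge never have the same finite label.

On the transcripts with $T(s)=\infty$, the measure $\Pi_{s,\infty}$ is at least $\frac34\Pi_{\infty,\infty}$. These transcripts have output 0, whereas under $\Pi_{s,\infty}$ the output is uniform. So $\Pr[T(s)=\infty]\le2/3$, which gives $\varphi\ge1/3$.

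Fix $e=(s,s')$, and put $p=\Pr[T(e)<T(s)]$. Let $\mathcal S$ be the set of partial transcripts, stopped at time $T(e)$, on which this event occurs. The factorization gives
$$\Pi_{s,\infty}(\mathcal S)\ge\tfrac34p,\qquad\Pi_{s,e}(\mathcal S)\le\tfrac34\Pi_{s,\infty}(\mathcal S).$$
Therefore
$$\mathsf h^2(\Pi_{s,e},\Pi_{s,\infty})\ge\tfrac34\big(1-\sqrt{3/4}\big)^2p\ge p/80.$$
In the same way, $\mathsf h^2(\Pi_{s',e},\Pi_{\infty,e})\ge\Pr[T(s')<T(e)]/80$.

If $e$ is violated, then $T(s')<T(e)$ or $T(e)<T(s)$. So (12) gives $\beta\le640\varepsilon$. By Lemma 9,
$$r\ge n^{1-C\varepsilon^{1/4}-o(1)}.$$
Since $n=N^{1/2-o(1)}$, the theorem follows. ∎
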